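\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\la{\lessapprox}
\def\ga{\gtrapprox}

\begin{document}

\title{Uniform affine restriction for polynomial hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Stein--Tomas theorem, with affine curvature as mitigating factor, for every polynomial surface in $\R^3$, with a constant depending only on the degree. This is one case of a uniform, scale-invariant $L^p$ restriction theorem which holds in every dimension $n\geq3$, for a range of $p$ extending beyond $\frac43$. The proof also covers compact real-analytic hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

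On a compact piece of a hypersurface in $\R^n$, $n\geq 3$, with non-vanishing Gaussian curvature, the theorem of Stein and Tomas (\cite{Stein}, \cite{T}) bounds the $L^q$ norm of $\hat f$ by $\|f\|_p$ when $1\leq p\leq\frac{2n+2}{n+3}$ and $q=\frac{n-1}{n+1}p'$. This paper is about what survives when the curvature may vanish and the hypersurface may be unbounded.

Put $m=n-1$. For a smooth real function $\phi$ on an open set $\Omega\subset\R^m$, write
$$\Gamma(\xi)=(\xi,\phi(\xi)),\qquad H=\operatorname{Hess}\phi,\qquad K=\det H,\qquad d\sigma=|K(\xi)|^{\frac1{n+1}}d\xi .$$
Thus $\sigma$ is affine surface measure, the analogue of the measure used by Sj\"olin \cite{S} for plane curves. The inequality in question is
\begin{equation}\label{main}
\left(\int_\Omega|\hat f(\Gamma(\xi))|^q\,d\sigma(\xi)\right)^{\frac1q}\leq C\|f\|_p,\qquad q=\frac{n-1}{n+1}\,p',
\end{equation}
for Schwartz functions $f$ on $\R^n$. It is invariant under all affine maps of $\R^n$. It is false for general smooth $\phi$; see \cite{CZ} and \cite{Li}.

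Most of the earlier work concerns $n=3$, $p=\frac43$, $q=2$. Kenig, Ponce and Vega \cite{KPV} treated sums of one-variable polynomials, among other examples. Carbery, Kenig and Ziesler \cite{CKZ} proved \eqref{main} for homogeneous polynomials, with $C$ depending on the polynomial, and asked whether $C$ could depend on the degree alone. Palle \cite{P} treated mixed homogeneous surfaces. Lee and Oh \cite{LO} reached the Stein--Tomas exponent for compact convex analytic hypersurfaces of finite type when $n=3,4$.

Two results apply to arbitrary polynomials. Oberlin \cite{O2} proved, in every dimension and uniformly in polynomials of given degree, the weak-type version of \eqref{main} at $p=\frac43$, in which $L^q(\sigma)$ is replaced by $L^{q,\infty}(\sigma)$. This gives \eqref{main} for $p<\frac43$. Li \cite{Li} proved the strong-type estimate at $p=\frac43$ for compact smooth surfaces in $\R^3$, but with $|K|^{\frac14+\epsilon}$ in place of $|K|^{\frac14}$, or with a loss of $R^\epsilon$ on balls of radius $R$. He left open whether the loss is necessary for polynomials. We show that it is not, and that $\frac43$ is not the end of the range.

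\begin{theorem}\label{thm1}
For every $n\geq3$ there is an exponent $p_n>\frac43$, depending only on $n$, with the following property. If $1<p<p_n$ and $\phi$ is a real polynomial of degree at most $d$ on $\Omega=\R^{n-1}$, then \eqref{main} holds with $C$ depending only on $n$, $p$ and $d$.
\end{theorem}

\begin{corollary}\label{cor1}
For every real polynomial $\phi$ on $\R^2$ of degree at most $d$,
$$\left(\int_{\R^2}|\hat f(\xi,\phi(\xi))|^2\,|\det\operatorname{Hess}\phi(\xi)|^{\frac14}d\xi\right)^{\frac12}\leq C_d\|f\|_{L^{4/3}(\R^3)}.$$
\end{corollary}

\noindent
{\bf Remarks:} 1. Corollary \ref{cor1} removes the homogeneity hypothesis from the theorem of \cite{CKZ} and answers the question on uniformity raised there. Its dual form is the Strichartz estimate
$$\big\||K(D)|^{\frac18}e^{it\phi(D)}u\big\|_{L^4(\R^3)}\leq C_d\|u\|_{L^2(\R^2)}.$$
When $n=3$, Theorem \ref{thm1} goes strictly beyond the Stein--Tomas range.

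2. The relation between $p$ and $q$ is forced by scaling, but our range of $p$ is not expected to be optimal. The number $p_n$ that we obtain is very close to $\frac43$. In particular, for $n\geq4$ we do not reach the Stein--Tomas exponent. The largest possible range is $p<\frac{2n}{n+1}$, and a proof of that would contain the restriction conjecture. For negatively curved surfaces in $\R^3$ the best range known to us is $p'>\frac{22}7$ \cite{GLX}.\medskip

The proof uses only finiteness properties of polynomials, so it gives more. Fix an o-minimal structure on the real field (see \cite{vdD}). A family of smooth functions $\phi_t$ on open sets $\Omega_t\subset\R^m$ is \emph{definable} if the set $\{(t,\xi,\phi_t(\xi))\mid\xi\in\Omega_t\}$ is definable in the structure.

\begin{theorem}\label{thm2}
If $1<p<p_n$, then \eqref{main} holds for all members of a definable family, with $C$ depending only on $p$ and the family.
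\end{theorem}

The polynomials of degree at most $d$ form a semi-algebraic family, so Theorem \ref{thm2} contains Theorem \ref{thm1}. In the structure $\R_{\rm an}$ it applies to any $\phi$ that is analytic near the closure of a cube $\Omega$. It therefore covers all compact real-analytic hypersurfaces, with no convexity or type condition. A reader interested only in polynomials may read ``semi-algebraic'' for ``definable'' throughout.

From now on $\phi$ belongs to a fixed definable family. The positive constants $C$ and $c$ may depend on the family, whereas exponents denoted by $B$ depend \emph{only on $n$}. All three may change at each occurrence. We write $|S|$ for Lebesgue measure and $\|\cdot\|$ for the operator norm of a matrix, and we set $s_0=\frac{19}5$.

The known theory for non-vanishing curvature enters through the next proposition, which is proved in Section 3. What matters is that $s_0<4$ and that the losses are polynomial.

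\begin{proposition}\label{prop2}
Let $\Lambda\geq2$, and let $X\subset\Omega$ be a Borel set with $|X|\geq\Lambda^{-1}$ on which $K\neq0$ and
\begin{equation}\label{bounds}
|\nabla\phi|<\Lambda,\qquad\|H\|<\Lambda,\qquad\|H^{-1}\|<\Lambda .
\end{equation}
Then there is a Borel set $X'\subset X$ with $|X'|\geq c\Lambda^{-B}$ such that, for all bounded $h$,
$$\left\|\int_{X'}e^{ix\cdot\Gamma(\xi)}h(\xi)\,d\xi\right\|_{L^{s_0}_x(\R^n)}\leq C\Lambda^B\|h\|_\infty .$$
\end{proposition}

We do not attempt to sum the strong-type estimate at $p=\frac43$ directly. Instead we prove a restricted weak-type estimate at a better exponent and interpolate. The starting point is the Jacobian inequality behind Oberlin's theorem (\cite{O1}, \cite{O2}), reproved in Lemma \ref{oberlin}. The main new step, Proposition \ref{inverse}, describes the sets for which the resulting $L^4$ extension estimate is nearly sharp. Such a set has a large subset on which \eqref{bounds} holds after an affine change of variables; the bound on $H^{-1}$ comes from a second Jacobian. By removing such subsets repeatedly, we split any bounded function into a part whose extension is small in $L^4$ and a part whose extension is controlled in $L^{s_0}$. The idea of combining a refined $L^4$ estimate with an estimate below $L^4$, in order to move along the scaling line, goes back to \cite{MVV} and \cite{TVV} in the case of elliptic surfaces.

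\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We work with the extension operator
$$Eg(x)=\int_\Omega e^{ix\cdot\Gamma(\xi)}g(\xi)\,d\sigma(\xi).$$
We may enlarge the family so that it is closed under the operations
\begin{equation}\label{affine}
\phi\longmapsto\tilde\phi,\qquad\tilde\phi(\zeta)=a\,\phi(L\zeta)+b\cdot\zeta,\qquad a>0,\quad L\in GL_m(\R),\quad b\in\R^m.
\end{equation}
The enlarged family is still definable. The new Hessian determinant is $a^m(\det L)^2K(L\zeta)$. If $a=|\det L|$, then the two graphs are related by a volume-preserving linear map of $\R^n$ which carries $\sigma$ to $\tilde\sigma$, and all Lebesgue norms of $Eg$ are unchanged. We call such a change \emph{unimodular}.

Call a set \emph{tame} if it is described by a first-order formula involving $\phi$, its derivatives, the field operations, the order, and arbitrary real parameters. Only a bounded number of formulas will be used. We need two standard facts (\cite{vdD}, Chapters 3 and 4; see \cite{BCR} for the semi-algebraic case):
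\begin{enumerate}
\item[(T1)] a tame set has at most $C$ connected components, where $C$ is independent of the parameters and of the member $\phi$ of the family;
\item[(T2)] the boundary of a tame subset of $\R^m$ has measure zero.
\end{enumerate}

\begin{lemma}\label{area}
Let $\Phi$ be a $C^1$ map from an open subset of $\R^k$ to $\R^k$, with tame graph. If $G$ and $D$ are Borel sets with $\Phi(G)\subset D$, then $\int_G|\det D\Phi|\leq C|D|$. In particular,
\begin{equation}\label{gauss}
\int_S|K|\,d\xi\leq C|D|\qquad\text{whenever }\nabla\phi(S)\subset D.
\end{equation}
\end{lemma}

\begin{proof}
A point at which $\det D\Phi\neq0$ is isolated in its fibre. By (T1), each fibre contains at most $C$ such points. Now apply the area formula.
\end{proof}

We say that a Borel set $F$ is \emph{admissible} if it lies in a compact subset of $\{\xi\in\Omega\mid K(\xi)\neq0\}$ and $\sigma(F)\leq1$. Let $F$ be admissible. For a Borel set $S\subset F$ and a point $\eta\in F$, put $v_\eta(\xi)=\nabla\phi(\xi)-\nabla\phi(\eta)$ and
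\begin{align*}
\Delta(S,\eta)&=\int_{S^m}|\det(v_\eta(\xi_1),\dots,v_\eta(\xi_m))|\,d\xi_1\cdots d\xi_m,\\
Z(S,\eta)&=\left\{\int_St(\xi)v_\eta(\xi)\,d\xi\ \Big|\ t:S\to[-1,1]\text{ measurable}\right\}.
\end{align*}
The set $Z(S,\eta)$ is a zonoid. It is compact, convex and symmetric, and its support function is $e\mapsto\int_S|e\cdot v_\eta|$. The classical formula for the volume of a zonoid (\cite{Sch}, Section 5.3) reads
\begin{equation}\label{zonoid}
|Z(S,\eta)|=\frac{2^m}{m!}\,\Delta(S,\eta).
\end{equation}

\begin{lemma}\label{john}
Suppose that $|S|>0$.

a) There are $L\in SL_m(\R)$ and a Borel set $S'\subset S$ with $|S'|\geq\frac12|S|$ such that $|Lv_\eta|\leq C\Delta(S,\eta)^{\frac1m}/|S|$ on $S'$.

b) If $|K|\geq\kappa$ on $S$, then $\Delta(S,\eta)\geq c\,\kappa|S|^n$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(S,\eta)$. By \eqref{gauss}, the preimage under $\nabla\phi$ of a hyperplane meets $S$ in a null set. So the support function of $Z(S,\eta)$ is positive on unit vectors, and $Z(S,\eta)$ has interior points. By John's theorem and \eqref{zonoid}, some $L\in SL_m(\R)$ maps $Z(S,\eta)$ into the ball of radius $C\Delta^{\frac1m}$ about the origin. Summing the support function of the image over the coordinate vectors gives $\int_S|Lv_\eta|\leq C\Delta^{\frac1m}$. Chebyshev's inequality now gives a).

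By a), $\nabla\phi(S')$ lies in an ellipsoid of volume at most $C\Delta/|S|^m$. Hence $\kappa|S|\leq C\Delta/|S|^m$ by \eqref{gauss}, which is b).
\end{proof}

Given a Borel set $A\subset\R^n$, we call $\xi,\eta\in F$ \emph{adjacent} if $\Gamma(\xi)+\Gamma(\eta)\in A$. This relation is symmetric. Let $N_A(\eta)$ be the set of points of $F$ adjacent to $\eta$. For $j\geq0$, let $T_j(A)$ be the $\sigma\times\sigma$ measure of the set of adjacent pairs $(\xi,\eta)$ with $2^j\leq|K(\xi)/K(\eta)|<2^{j+1}$. The next lemma is essentially due to Oberlin, who works with differences instead of sums.

\begin{lemma}\label{oberlin}
For every admissible $F$ and every Borel set $A\subset\R^n$,
\begin{gather}
\int_F\Delta(N_A(\eta),\eta)\,d\eta\leq C|A|^m,\label{jac1}\\
T_j(A)\leq C\,2^{-\frac j{n(n+1)}}|A|^{\frac mn}.\label{offdiag}
\end{gather}
\end{lemma}

\begin{proof}
Consider the map
$$(\eta,\xi_1,\dots,\xi_m)\longmapsto(\Gamma(\xi_1)+\Gamma(\eta),\dots,\Gamma(\xi_m)+\Gamma(\eta))$$
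from $\Omega^n\subset\R^{mn}$ to $\R^{mn}$. Use $u_i=\xi_i+\eta$ as variables in place of the $\xi_i$. Up to sign, the Jacobian is then that of $\eta\mapsto(\phi(u_i-\eta)+\phi(\eta))_{i=1}^m$, so its modulus is $|\det(v_\eta(\xi_1),\dots,v_\eta(\xi_m))|$. If each $\xi_i$ is adjacent to $\eta$, the image point lies in $A^m$. Thus \eqref{jac1} follows from Lemma \ref{area}.

Next fix $\eta\in F$, let $\kappa=2^j|K(\eta)|$, and let $S_\eta$ be the part of $N_A(\eta)$ on which $\kappa\leq|K|<2\kappa$. Since $\sigma(S_\eta)\leq(2\kappa)^{\frac1{n+1}}|S_\eta|$, Lemma \ref{john} b) gives
$$\Delta(N_A(\eta),\eta)\geq c\,\kappa|S_\eta|^n\geq c\,2^{\frac j{n+1}}|K(\eta)|^{\frac1{n+1}}\sigma(S_\eta)^n.$$
By \eqref{jac1}, therefore,
$$\int_F\sigma(S_\eta)^n\,d\sigma(\eta)\leq C\,2^{-\frac j{n+1}}|A|^m.$$
As $T_j(A)=\int_F\sigma(S_\eta)\,d\sigma(\eta)$ and $\sigma(F)\leq1$, H\"older's inequality gives \eqref{offdiag}.
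\end{proof}

We can now state the inverse theorem on which the proof rests.

\begin{proposition}\label{inverse}
Let $F$ be admissible and let $0<\gamma\leq1$. Suppose that $\|Eg\|_4\geq\gamma$ for some $g$ with $|g|\leq\chi_F$. Then there is a Borel set $F'\subset F$ such that
$$\sigma(F')\geq c\gamma^B\qquad\text{and}\qquad\|Eh\|_{s_0}\leq C\gamma^{-B}\quad\text{whenever }|h|\leq\chi_{F'}.$$
\end{proposition}

We postpone the proof and first deduce the theorems. For $s\geq s_0$, define $r(s)$ by
$$\frac1{r(s)}=1-\frac{n+1}{(n-1)s}.$$

\begin{corollary}\label{weak}
There is an exponent $s_1\in(s_0,4)$, depending only on $n$, such that
\begin{equation}\label{rwt}
\|Eg\|_{L^{s_1,\infty}(\R^n)}\leq C\sigma(F)^{1/r(s_1)}
\end{equation}
whenever $F\subset\Omega$ is a Borel set with $\sigma(F)<\infty$ and $|g|\leq\chi_F$.
\end{corollary}

\begin{proof}
Suppose first that $F$ is admissible. Fix the exponent $B$ of Proposition \ref{inverse}, and let $0<\gamma\leq1$. We start with $F_0=F$. As long as $\|E(g\chi_{F_k})\|_4\geq\gamma$, we apply the proposition to $F_k$ and put $F_{k+1}=F_k\setminus F_k'$. Each step removes $\sigma$-measure at least $c\gamma^B$, so the process stops after at most $C\gamma^{-B}$ steps. By the triangle inequality we obtain a splitting
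$$g=g_0+g_1,\qquad\|Eg_0\|_4<\gamma,\qquad\|Eg_1\|_{s_0}\leq C\gamma^{-2B}.$$
Hence, for $0<\lambda\leq1$,
$$|\{|Eg|>2\lambda\}|\leq\gamma^4\lambda^{-4}+C\gamma^{-2Bs_0}\lambda^{-s_0}.$$
Choose $\gamma=\lambda^\theta$, where
$$\theta=\frac{4-s_0}{4+2Bs_0},\qquad s_1=4-4\theta=s_0+2Bs_0\theta.$$
Both terms are then at most $C\lambda^{-s_1}$. For $\lambda>1$ the level set is empty, because $|Eg|\leq\sigma(F)\leq1$. So $\|Eg\|_{L^{s_1,\infty}}\leq C$.

Now let $F$ be any Borel subset of a compact subset of $\{K\neq0\}$, with $\sigma(F)>0$. Replace $\phi$ by $a\phi$, where $a^{\frac{n-1}{n+1}}\sigma(F)=1$. Then $F$ becomes admissible, and the new extension operator is
$$\tilde Eg(x',x_n)=\sigma(F)^{-1}Eg(x',ax_n).$$
Therefore $\|Eg\|_{L^{s_1,\infty}}\leq C\sigma(F)a^{1/s_1}$, which is \eqref{rwt}.

For general $F$, exhaust $\{K\neq0\}$ by compact sets. The corresponding extensions converge uniformly to $Eg$, so \eqref{rwt} passes to the limit.
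\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
We interpolate \eqref{rwt} with the trivial bound $\|Eg\|_\infty\leq\|g\|_{L^1(\sigma)}$. By the Marcinkiewicz theorem (\cite{SW}, Chapter V), $E$ maps $L^{r(s),s}(\sigma)$ to $L^s(\R^n)$ for $s_1<s<\infty$. Since $s>3\geq\frac{2n}{n-1}$, we have $r(s)\leq s$, and so $E$ maps $L^{r(s)}(\sigma)$ to $L^s(\R^n)$. The dual statement is \eqref{main} with $p=s'$. We may therefore take $p_n=s_1'>\frac43$.
\end{proof}

\subsection{Proof of Proposition \ref{inverse}}

In this proof $U\la V$ means that $U\leq C\gamma^{-B}V$. The proposition is unaffected by unimodular changes. When we make one, we transport all sets along with it, including the set $A$ chosen below; this preserves $|A|$ and the adjacency relation.

\medskip\noindent
{\it Step 1: many sums lie in a small set.} Let $\nu$ be the image of $(\chi_F\sigma)\times(\chi_F\sigma)$ under $(\xi,\eta)\mapsto\Gamma(\xi)+\Gamma(\eta)$. Its mass is at most 1. By symmetry and \eqref{offdiag},
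$$\nu(A)\leq2\sum_{j\geq0}T_j(A)\leq C|A|^{\frac mn}$$
for every Borel set $A$. So $\nu$ has a density $\rho$, and taking $A=\{\rho>t\}$ shows that $|\{\rho>t\}|\leq Ct^{-n}$.

The function $(Eg)^2$ is the Fourier transform of a measure dominated in modulus by $\nu$. Plancherel's theorem therefore gives $\int\rho^2\geq2\beta$, where $\beta=c\gamma^4\leq1$. On the other hand, since $n\geq3$,
$$\int_{\rho\leq\beta}\rho^2\leq\beta,\qquad\int_{\rho>t}\rho^2\leq Ct^{2-n}\leq\frac Ct\quad(t\geq1).$$
Choose $t\la1$ so that the last integral is at most $\frac\beta2$, and fix $A=\{\rho>\beta\}$. Then $|A|\leq\beta^{-1}$ and
$$t\,\nu(A)\geq\int_{\beta<\rho\leq t}\rho^2\geq\frac\beta2.$$
Writing $\alpha=\nu(A)$, we have
\begin{equation}\label{A}
|A|\la1,\qquad\alpha\ga1.
\end{equation}

\medskip\noindent
{\it Step 2: normalizing the curvature.} By \eqref{offdiag} and \eqref{A}, there is a positive integer $J$ with $2^J\la1$ and $\sum_{j\geq J}T_j(A)\leq\frac\alpha4$. Let $G$ be the set of adjacent pairs with $2^{-J}<|K(\xi)/K(\eta)|<2^J$. It is symmetric, and its $\sigma\times\sigma$ measure is at least $\frac\alpha2$. Denote its sections by $G_\eta$, and let $D=\{\eta\in F\mid\sigma(G_\eta)\geq\frac\alpha4\}$. Since $\sigma(F)\leq1$,
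$$\int_F\sigma(G_\xi\cap D)\,d\sigma(\xi)=\int_D\sigma(G_\eta)\,d\sigma(\eta)\geq\frac\alpha4.$$
So there is a point $\xi_0\in F$ with $\sigma(G_{\xi_0}\cap D)\geq\frac\alpha4$. The pairs $(\xi,\eta)\in G$ with $\eta\in G_{\xi_0}\cap D$ have measure at least $\alpha^2/16$. Both members of such a pair lie in
$$F^*=\{\xi\in F\mid4^{-J}\leq|K(\xi)/K(\xi_0)|\leq4^J\}.$$

The unimodular change \eqref{affine} with $L=\tau I$, $a=\tau^m$, $b=0$ multiplies $K$ by $\tau^{m^2+2m}$. We may thus assume that $|K(\xi_0)|=1$. Then
\begin{equation}\label{Kone}
1\la|K|\la1\ \text{ on }F^*,\qquad\text{and hence}\qquad|F^*|\la1.
\end{equation}
Put $N(\eta)=N_A(\eta)\cap F^*$ and $\Delta(\eta)=\Delta(N(\eta),\eta)$. The lower bound just obtained, together with \eqref{jac1} and \eqref{A}, gives
\begin{equation}\label{graph}
\int_{F^*}|N(\eta)|\,d\eta\ga1,\qquad\int_{F^*}\Delta(\eta)\,d\eta\la1.
\end{equation}

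We shall twice use the following observation:
\begin{enumerate}
\item[$(*)$] If $S\subset F^*$ and $\int_S|N(\eta)|\,d\eta\ga1$, then there is a set of points $\xi\in F^*$, of measure $\ga1$, on which $|N(\xi)\cap S|\ga1$ and $\Delta(\xi)\la1$.
\end{enumerate}
Indeed, by symmetry the function $\xi\mapsto|N(\xi)\cap S|$ has integral $\ga1$ over $F^*$. It is bounded by $|F^*|\la1$, so it is $\ga1$ on a set of measure $\ga1$. By \eqref{graph} and Chebyshev's inequality, $\Delta\la1$ on at least half of that set.

\medskip\noindent
{\it Step 3: normalizing the gradient.} Let $Y_0$ be the set of $\eta\in F^*$ for which $|N(\eta)|$ is at least half of its mean value over $F^*$. Then $|N(\eta)|\ga1$ on $Y_0$, and $\int_{Y_0}|N(\eta)|\,d\eta\ga1$. By $(*)$ there is a point $\xi_1\in F^*$ with $|N(\xi_1)\cap Y_0|\ga1$ and $\Delta(\xi_1)\la1$. Apply Lemma \ref{john} a) to $N(\xi_1)\cap Y_0$ and $\xi_1$. We obtain $L\in SL_m(\R)$ and a set $Y\subset Y_0$ with $|Y|\ga1$ such that
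$$|L(\nabla\phi(\eta)-\nabla\phi(\xi_1))|\la1\qquad(\eta\in Y).$$
Replace $\phi$ by $\zeta\mapsto\phi(L^t\zeta)-\nabla\phi(\xi_1)\cdot L^t\zeta$. This unimodular change preserves $K$, $\Delta$ and Lebesgue measure on $\R^m$. After it,
\begin{equation}\label{Ybound}
|\nabla\phi|\leq\Lambda_0\ \text{ on }Y,\qquad\text{for some }\Lambda_0\la1.
\end{equation}

Since $Y\subset Y_0$, we have $\int_Y|N(\eta)|\,d\eta\ga1$. A second use of $(*)$ gives a set $X_0\subset F^*$ with $|X_0|\ga1$ such that, writing $Y_\xi=N(\xi)\cap Y$,
$$|Y_\xi|\ga1\quad\text{and}\quad\Delta(\xi)\la1\qquad(\xi\in X_0).$$
We claim that
\begin{equation}\label{spread}
\int_{Y_\xi}|e\cdot v_\xi(\eta)|\,d\eta\ga1\qquad\text{for all }\xi\in X_0\text{ and all unit vectors }e.
\end{equation}
To see this, consider the points $\eta\in Y$ with $|e\cdot v_\xi(\eta)|\leq\epsilon$. By \eqref{Ybound}, their gradients lie in the intersection of a ball of radius $\Lambda_0$ with a slab of width $2\epsilon$. By \eqref{gauss} and \eqref{Kone}, these points form a set of measure $\la\epsilon$. For a suitable $\epsilon\ga1$ this is less than $\frac12|Y_\xi|$, and \eqref{spread} follows.

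Next we bound the gradient on $X_0$. Let $\xi\in X_0$. By \eqref{spread}, the zonoid $Z(Y_\xi,\xi)$ contains a ball about the origin of radius $\ga1$. It also contains the point $z=\int_{Y_\xi}v_\xi(\eta)\,d\eta$. By convexity and \eqref{zonoid},
$$|z|\la|Z(Y_\xi,\xi)|\leq C\Delta(\xi)\la1.$$
But $|z|\geq|Y_\xi|\,(|\nabla\phi(\xi)|-\Lambda_0)$. It follows that
\begin{equation}\label{Xbound}
|\nabla\phi|\leq\Lambda_1\ \text{ on }X_0,\qquad\text{for some }\Lambda_1\la1.
\end{equation}

\medskip\noindent
{\it Step 4: bounding the Hessian.} For $1\leq i\leq m$, define $\Phi_i:\Omega\times\Omega\to\R^n\times\R^{m-1}=\R^{2m}$ by
$$\Phi_i(\xi,\eta)=\big(\Gamma(\xi)+\Gamma(\eta),\ (\partial_k\phi(\xi))_{k\neq i}\big).$$
Use $\xi$ and $u=\xi+\eta$ as variables. Up to sign, the Jacobian of $\Phi_i$ is the determinant of the $m$ vectors $v_\xi(\eta)$ and $H(\xi)e_k$, $k\neq i$, where the $e_k$ are the coordinate vectors. By Cramer's rule, for $K(\xi)\neq0$,
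$$|\det D\Phi_i(\xi,\eta)|=|K(\xi)|\,\big|e_i\cdot H(\xi)^{-1}v_\xi(\eta)\big|.$$
If $\xi\in X_0$ and $\eta\in Y_\xi$, then $\Phi_i(\xi,\eta)\in A\times[-\Lambda_1,\Lambda_1]^{m-1}$ by \eqref{Xbound}. We apply Lemma \ref{area}, sum over $i$, and use \eqref{A} and \eqref{Kone}. This gives
$$\int_{X_0}\int_{Y_\xi}|H(\xi)^{-1}v_\xi(\eta)|\,d\eta\,d\xi\la1.$$
For each $\xi\in X_0$, let $e$ be a unit eigenvector of the symmetric matrix $H(\xi)^{-1}$ whose eigenvalue has largest modulus. Then $|H(\xi)^{-1}v|\geq\|H(\xi)^{-1}\|\,|e\cdot v|$ for all $v$. So \eqref{spread} yields
$$\int_{X_0}\|H(\xi)^{-1}\|\,d\xi\la1.$$
Consequently $\|H^{-1}\|\la1$ on a set $X\subset X_0$ with $|X|\geq\frac12|X_0|$. On this set we also have $\|H\|\leq|K|\,\|H^{-1}\|^{m-1}\la1$.

Thus $X$ satisfies the hypotheses of Proposition \ref{prop2} for some $\Lambda\la1$. Let $F'$ be the subset $X'$ which that proposition provides. By \eqref{Kone}, the density of $\sigma$ is both $\ga1$ and $\la1$ on $F'$. Hence $\sigma(F')\ga1$, and $\|Eh\|_{s_0}\la1$ whenever $|h|\leq\chi_{F'}$. This proves Proposition \ref{inverse}.\qed

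\section{Proof of Proposition \ref{prop2}}

We first state the published results that we use. Call a matrix \emph{standard} if it is diagonal with diagonal entries $\pm1$, with one exception: when $m=2$, the two indefinite diagonal matrices are replaced by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{theorem}\label{known}
There are $k_0\geq3$, $\epsilon_0>0$ and $C$, depending only on $n$, with the following property. Let $\psi$ be smooth on $[-2,2]^m$, with $\psi(0)=0$, $\nabla\psi(0)=0$ and $\operatorname{Hess}\psi(0)$ standard. Suppose that $|\partial^\alpha\psi|\leq\epsilon_0$ for $3\leq|\alpha|\leq k_0$. Then
$$\left\|\int_{[-1,1]^m}e^{iy\cdot(\zeta,\psi(\zeta))}h(\zeta)\,d\zeta\right\|_{L^{s_0}_y(\R^n)}\leq C\|h\|_\infty.$$
\end{theorem}

For $n\geq4$ we have $\frac{2n+2}{n-1}\leq\frac{10}3<s_0$, so this follows from the Stein--Tomas theorem, whose constant involves only finitely many derivatives of $\psi$ \cite{Stein}. For $n=3$ and definite Hessian it is due to Tao, Vargas and Vega, who prove the estimate for all exponents greater than $\frac{34}9$, uniformly over elliptic phases (\cite{TVV}, Section 2 and line 8 of Table 1). For $n=3$ and indefinite Hessian it is due to Buschenhenke, M\"uller and Vargas, who prove it for all exponents greater than $\frac{13}4$, uniformly over the class just described (\cite{BMV}, Theorem 1.2).

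Our task is to find a cube which captures a fair share of $X$ and on which the derivatives of $\phi$ are under control. The argument is an elementary one of the kind familiar from the work of Yomdin and Gromov (see \cite{YC}). For $V\subset\R^m$ and $\epsilon>0$, write
$$V^\epsilon=\{v\mid v+[-\epsilon,\epsilon]^m\subset V\}.$$

\begin{lemma}\label{erode}
If $V$ is tame and lies in a cube of side $R$, then $|V\setminus V^\epsilon|\leq C\epsilon R^{m-1}$.
\end{lemma}

\begin{proof}
Put $V_0=V$ and $V_i=\{v\mid v+te_i\in V_{i-1}\text{ for all }|t|\leq\epsilon\}$. These sets are tame and decreasing, and $V_m=V^\epsilon$. By (T1), a line parallel to $e_i$ meets $V_{i-1}$ in at most $C$ intervals, possibly degenerate. It therefore meets $V_{i-1}\setminus V_i$ in a set of length at most $C\epsilon$. Integrate over these lines and sum over $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
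Let $W\supset X$ be the open tame set on which $K\neq0$ and \eqref{bounds} holds. On $W$ we have $\Lambda^{-m}\leq|K|\leq\Lambda^m$.

We first localize to a unit cube. The map $\nabla\phi$ is a local diffeomorphism on $W$, so by (T1) each of its fibres in $W$ has at most $C$ points. Order each fibre lexicographically, and let $W_j$ be the interior of the set of points which come $j$th in their fibre. The sets $W_j$ are tame, and by (T2) they cover almost all of $W$. Fix $j$ with $|X\cap W_j|\geq c\Lambda^{-1}$.

Now $\nabla\phi$ is a diffeomorphism of $W_j$ onto an open tame set $V\subset[-\Lambda,\Lambda]^m$, and $P=\nabla\phi(X\cap W_j)$ satisfies $|P|\geq c\Lambda^{-m-1}$. Take $\epsilon=c_1\Lambda^{-2m}$ with $c_1$ small. Lemma \ref{erode} gives $|P\cap V^\epsilon|\geq\frac12|P|$. Cover $[-\Lambda,\Lambda]^m$ by at most $C(\Lambda/\epsilon)^m$ cubes of side $\epsilon$. One of them, say $Q$, satisfies $|Q\cap P\cap V^\epsilon|\geq c\Lambda^{-B}$. Since $Q$ meets $V^\epsilon$, it is contained in $V$.

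On $Q$ the inverse of $\nabla\phi|_{W_j}$ has derivative of norm at most $\Lambda$ and Jacobian of modulus at least $\Lambda^{-m}$. It therefore maps $Q\cap P$ to a subset of $X$ of diameter at most $\sqrt m\,\Lambda\epsilon<\frac12$ and of measure at least $c\Lambda^{-B}$. So there is an open unit cube $Q_0$ with
$$\delta:=|X\cap Q_0|\geq c\Lambda^{-B}.$$

Next we discard the points at which higher derivatives are large. Put $U_2=W\cap Q_0$ and $M_2=\Lambda$. For $2\leq k<k_0$, and with $C_1\geq1$ to be chosen, put
$$M_{k+1}=\frac{C_1M_k}\delta,\qquad U_{k+1}=\{\xi\in U_k\mid|\partial^\alpha\phi(\xi)|<M_{k+1}\text{ for all }|\alpha|=k+1\}.$$
These sets are tame, the numbers $M_k$ being parameters. Let $|\beta|=k$, fix a sign, and fix a line parallel to $e_i$. The points of $U_k$ on this line at which $\pm\partial_i\partial^\beta\phi\geq M_{k+1}$ form at most $C$ intervals. Since $|\partial^\beta\phi|<M_k$ on $U_k$, each interval has length at most $2M_k/M_{k+1}$. Hence $|U_k\setminus U_{k+1}|\leq C\delta/C_1$, with $C$ independent of $C_1$.

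Choose $C_1$ so large that $U=U_{k_0}$ satisfies $|U_2\setminus U|\leq\frac\delta4$. Then $M=M_{k_0}\leq C\Lambda^B$, and $|\partial^\alpha\phi|\leq M$ on $U$ for $2\leq|\alpha|\leq k_0$. By Lemma \ref{erode}, we can choose $\epsilon_1=c\delta\leq1$ so that $|U\setminus U^{\epsilon_1}|\leq\frac\delta4$. Then
$$|X\cap U^{\epsilon_1}|\geq\frac\delta2.$$

Finally we rescale. Let $r=c_2\,\epsilon_1\Lambda^{-k_0/2}M^{-1}$ with $c_2$ small, so that $c\Lambda^{-B}\leq r\leq1$. Divide $Q_0$ into at most $C(\Lambda^{\frac12}/r)^m$ cubes of diameter at most $r\Lambda^{-\frac12}$. One of these meets $X\cap U^{\epsilon_1}$ in a set $X'$ with $|X'|\geq c\Lambda^{-B}$.

Fix $\xi_*\in X'$. The eigenvalues of $H(\xi_*)$ have moduli between $\Lambda^{-1}$ and $\Lambda$. So there is a matrix $L$ with $\|L\|,\|L^{-1}\|\leq\Lambda^{\frac12}$ such that $L^tH(\xi_*)L$ is standard. Define
$$\psi(\zeta)=r^{-2}\big[\phi(\xi_*+rL\zeta)-\phi(\xi_*)-r\nabla\phi(\xi_*)\cdot L\zeta\big].$$
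If $c_2$ is small enough, then for $\zeta\in[-2,2]^m$ we have
$$\xi_*+rL\zeta\in\xi_*+[-\epsilon_1,\epsilon_1]^m\subset U$$
and
$$|\partial^\alpha\psi(\zeta)|\leq Cr\Lambda^{k_0/2}M\leq\epsilon_0\qquad(3\leq|\alpha|\leq k_0).$$
Thus $\psi$ satisfies the hypotheses of Theorem \ref{known}. Moreover $X'\subset\xi_*+rL[-1,1]^m$, because $X'$ has diameter at most $r\Lambda^{-\frac12}$.

The substitution $\xi=\xi_*+rL\zeta$ gives
$$\left|\int_{X'}e^{ix\cdot\Gamma(\xi)}h(\xi)\,d\xi\right|=r^m|\det L|\left|\int_{[-1,1]^m}e^{iy\cdot(\zeta,\psi(\zeta))}(h\chi_{X'})(\xi_*+rL\zeta)\,d\zeta\right|,$$
where $x=(x',x_n)$ and $y=\big(rL^t(x'+x_n\nabla\phi(\xi_*)),\,r^2x_n\big)$. The map $x\mapsto y$ has determinant of modulus $r^{m+2}|\det L|$. By Theorem \ref{known}, the $L^{s_0}_x$ norm of the left-hand side is at most
$$Cr^m|\det L|\,\big(r^{m+2}|\det L|\big)^{-\frac1{s_0}}\|h\|_\infty\leq C\Lambda^B\|h\|_\infty.$$
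Every exponent $B$ above was determined by $m$ and $k_0$, and hence by $n$ alone.
\end{proof}

\end{document}
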